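# Every unipotent contribution to Arthur's trace formula for GL(n), and a hook formula for the global coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a number field. We express the contribution of every unipotent orbit to Arthur's trace formula for $GL(n)/F$ as a regularized global weighted orbital integral. We deduce a closed formula for all of Arthur's unipotent global coefficients in terms of the partial Dedekind zeta function. As an application we prove, with a smaller exponent, the bound conjectured by Matz for the normalized coefficients.

## 1. Introduction

### 1.1. The problem and earlier results

Let $F$ have degree $d$ and absolute discriminant $D_F$, and let $G=GL(n)$. As in [C1], we work on the Lie algebra $\mathfrak g$. The map $Y\mapsto 1+Y$ transfers the statements to the group [C1, §1.3].

A partition $\mu=(n_1\ge\dots\ge n_r)$ of $n$ determines the Levi subgroup $M=\prod GL(n_i)$ and its Richardson orbit $\mathfrak o=\mathfrak o_\mu$, defined by $\dim\ker Y^k=n_1+\dots+n_k$. We say that such $Y$ have *type* $\mu$. Every nilpotent orbit arises in this way.

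For $f\in\mathcal S(\mathfrak g(\mathbb A))$, the contribution $J^T_{\mathfrak o}(f)$ is the unique polynomial in $T$ such that
$$\int_{G(F)\backslash G(\mathbb A)^1}F^G(g,T)\sum_{Y\in\mathfrak o(F)}f(g^{-1}Yg)\,dg=J^T_{\mathfrak o}(f)+o(1)\tag{1}$$
as $T\to\infty$ along any ray in the open positive chamber ([A3, Thm 4.2], [C2, §3.2]). Here $F^G$ is Arthur's truncation function.

Let $S$ be a finite set of places containing the archimedean ones. Let $\mathbf 1_v$ be the characteristic function of $\mathfrak g(\mathcal O_v)$, and $\mathbf 1^S=\bigotimes_{v\notin S}\mathbf 1_v$. Arthur's fine expansion [A3, §8] reads
$$J^{0}_{\mathfrak o}(f_S\otimes\mathbf 1^S)=\sum_{(L,\mathfrak o')}\frac{|W^L|}{|W|}\,a^L(S,\mathfrak o')\,J_L^G(\mathfrak o',f_S).\tag{2}$$
The sum is over semistandard Levi subgroups $L$ and nilpotent $L$-orbits $\mathfrak o'$ that induce to $\mathfrak o$. Arthur computed the coefficients only for $\mathfrak o'=0$. The best earlier results are the following.

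* For $n_1>\dots>n_r$, Chaudouard [C1] wrote $J^T_{\mathfrak o}(f)$ as a convergent global weighted orbital integral. He obtained the coefficients as adelic integrals, not evaluated in general.
* For $n_1=\dots=n_r$, Chaudouard [C2] computed the contribution and the coefficients. This followed unpublished work of Finis and Lapid on the regular orbit, and [CL] over function fields.
* For a restricted class of test functions, [C3] expresses the unipotent contributions through zeta functions and integrals of Eisenstein series.
* The coefficients for $n\le3$ are known; see [HW, Ma]. The recent preprint [WCZP] treats $n=4$; see Remark 6.1.
* Matz [Ma] bounded all the coefficients, with an unspecified power of $D_F$.

We remove all restrictions on $n$, $\mu$ and $f$, and we evaluate all the coefficients.

### 1.2. Conventions

We use Arthur's notation $\mathcal P(M)$, $\mathcal F(M)$, $\mathcal L(M)$. The standard maximal compact subgroups $K_v$ have volume 1. Fix Haar measures on the $F_v$, with $\operatorname{vol}\mathcal O_v=1$ for finite $v$, and a Haar measure on $\mathbb A^\times$. Matrix entries then give measures on unipotent radicals and their Lie algebras. The rule $dg=dm\,dn\,dk$ gives measures on $G(\mathbb A)$ and its Levi subgroups.

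We identify $\mathfrak a_L$ with $\mathbb R^k$ through the values of $\log|\det|$ on the blocks, and use Lebesgue measure. This fixes the measures on $L(\mathbb A)^1$ and $\mathfrak a_M^L$. Put $\operatorname{vol}_M=\operatorname{vol}(M(F)\backslash M(\mathbb A)^1)$.

The orbit $\mathfrak o(F_v)$ carries the measure
$$\int f(Y)\,dY_v=\int_{K_v}\int_{\mathfrak n_P(F_v)}f(k^{-1}Uk)\,dU\,dk .\tag{3}$$
It is invariant and independent of $P\in\mathcal P(M)$ [C1, §7.3]. The distributions $J_L^G$ are normalized as in [C1, §8.5]. On the group, this corresponds to the factor $|a^\alpha-1|$ in Arthur's limit formula. His factor $|a^\alpha-a^{-\alpha}|$ gives the same result when $S$ contains the places above 2.

Put $\zeta_v(s)=(1-q_v^{-s})^{-1}$ for finite $v$, and $\zeta_v=1$ otherwise. Let $\zeta^S=\prod_{v\notin S}\zeta_v$. Let $\rho$ and $\rho^S$ be the residues of $\zeta_F$ and $\zeta^S$ at 1.

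Write $[r]=\{1,\dots,r\}$. For $I\subset[r]$, let $\mu_I$ be the partition $(n_i)_{i\in I}$. Let $W_\mu$ be the group of permutations of $[r]$ that preserve $i\mapsto n_i$. Its orbits are called *classes*. Put
$$E=\{i:n_i=n_{i+1}\},\qquad b=|E|.$$
There are $r-b$ classes. The main theorem of [C1] concerns the case $b=0$.

### 1.3. The contribution of an orbit

A *set function* is a real function $z$ on the subsets of $[r]$ with $z(\emptyset)=0$. We regard $H\in\mathbb R^r=\mathfrak a_M$ as the *additive* set function $H(I)=\sum_{i\in I}H_i$.

A group $P\in\mathcal P(M)$ corresponds to an ordering of $[r]$. Let $z_P\in\mathbb R^r$ be the point that agrees with $z$ on the initial segments of that ordering. Then $(e^{\langle\lambda,z_P\rangle})_P$ is a $(G,M)$-family. We write $w_L^Q(z)$ for its weights in the sense of [A2, §6], and $w=w_M^G$. The function $w$ is a homogeneous polynomial of degree $r-1$.

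For $T\in\mathbb R^n$ with $\sum T_i=0$, put
$$\varpi_m(T)=T_1+\dots+T_m,\qquad t_T(I)=\varpi_{\sum_{i\in I}n_i}(T).$$

Let $\mathcal D=\mathcal D_\mu$ be the space of $W_\mu$-invariant set functions that vanish on singletons. For $i\in E$, with class $C$, define $\xi_i\in\mathcal D$ by
$$\xi_i(I)=\max\bigl(0,\ |I\cap C|-|[i]\cap C|\bigr).$$

An element $Y\in\mathfrak o(F_v)$ has a Jordan basis $(e_{c,h})_{1\le h\le r,\ 1\le c\le n_h}$, with $Ye_{c,h}=e_{c,h-1}$ and $e_{c,0}=0$. Put
$$h_c(I)=\#\{i\in I:n_i\ge c\},\qquad \omega_I=\bigwedge_{c}\ \bigwedge_{h\le h_c(I)}e_{c,h},$$
$$\delta_Y(I)=\log\|\omega_I\|-\sum_{i\in I}\log\|\omega_{\{i\}}\|.$$
Here $\|\cdot\|$ is the standard $K_v$-invariant norm, with $\|ax\|=|a|_v\|x\|$. By Lemma 3.2, $\delta_Y\in\mathcal D$ depends only on $Y$. Over $F_S$ or $\mathbb A$ we sum $\delta$ over the places.

Let $X$ be the element whose Jordan basis is the standard basis, ordered first by $h$ and then by $c$. Its $G(\mathbb A)$-orbit $\mathfrak o(\mathbb A)$ carries the invariant measure
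$$d^*Y=\rho^{-b}\prod_v\zeta_v(1)^b\,dY_v$$
(see Lemma 4.1).

**Theorem A.** *Let $\mu$ be any partition and $f\in\mathcal S(\mathfrak g(\mathbb A))$.*

1. *For $\Lambda\in\mathcal D^*_{\mathbb C}$, the integral*
$$Z(f,\Lambda)=\int_{\mathfrak o(\mathbb A)}f(Y)\,e^{-\Lambda(\delta_Y)}\,d^*Y$$
*converges absolutely when $\operatorname{Re}\Lambda$ is small and $\operatorname{Re}\Lambda(\xi_i)>0$ for all $i\in E$. The function $Z^*(f,\Lambda)=Z(f,\Lambda)\prod_{i\in E}\Lambda(\xi_i)$ extends holomorphically to a neighbourhood of $0$.*
2. *For all $T$,*
$$J^T_{\mathfrak o}(f)=\frac{\operatorname{vol}_M}{|W_\mu|}\;w(t_T-\partial_\Lambda)\,Z^*(f,\Lambda)\Big|_{\Lambda=0}.$$

For a polynomial $p$ on $\mathcal D$, the symbol $p(-\partial_\Lambda)$ denotes the constant coefficient operator that multiplies $e^{-\Lambda(z)}$ by $p(z)$. When $b=0$ the formula becomes $\operatorname{vol}_M\int f(Y)\,w(t_T+\delta_Y)\,d^*Y$, which is the main theorem of [C1].

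### 1.4. The coefficients

A box $\square=(i,c)$ of $\mu$, with $c\le n_i$, has arm $a(\square)=n_i-c$ and leg $l(\square)=\#\{j>i:n_j\ge c\}$. Given power series $\psi=(\psi_a)_{a\ge0}$ with constant term 1, put
$$\Psi_\mu(s)=\prod_{\square\in\mu}\psi_{a(\square)}\bigl(l(\square)s\bigr),$$
$$\kappa_\mu[\psi]=[s^{r-1}]\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\Psi_{\mu_B}(s).$$
Here $\pi$ runs over the set partitions of $[r]$, and $[s^k]$ extracts a coefficient. We use the series
$$\psi_0^S(s)=\frac{s\,\zeta^S(1+s)}{\rho^S},\qquad \psi_a^S(s)=\frac{\zeta^S(1+a+s)}{\zeta^S(1+a)}\quad(a\ge1),$$
and, for finite $v$, the series $\psi_{v,a}(s)=\zeta_v(1+a+s)/\zeta_v(1+a)$ for $a\ge0$.

**Theorem B.** *For every $\mu$ and $S$,*
$$\boxed{\,a^{G}(S,\mathfrak o_\mu)=\frac{\operatorname{vol}_M}{|W_\mu|}\,\kappa_\mu[\psi^S].\,}$$
*The coefficients of a Levi subgroup are the products of those of its blocks. Moreover, $J_M^G(0,\mathbf 1_v)=\kappa_\mu[\psi_v]$ for every finite place $v$.*

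By the exponential formula, the boxed identity is equivalent to
$$\sum_\mu\frac{a^{GL(|\mu|)}(S,\mathfrak o_\mu)}{\operatorname{vol}_{M_\mu}}\,x_\mu=\operatorname*{Res}_{s=0}\ \log\Bigl(1+\sum_\mu\frac{x_\mu}{|W_\mu|\,s^{r}}\prod_{\square\in\mu}\psi^S_{a(\square)}(l(\square)s)\Bigr).$$
Here $x_\mu=x_{n_1}\cdots x_{n_r}$, and the sums are over all nonempty partitions. With $c_{a,k}=[s^k]\psi_a^S$, the first values are as follows.

| $\mu$ | $a^G/\operatorname{vol}_M$ | $\mu$ | $a^G/\operatorname{vol}_M$ |
|---|---|---|---|
| $(1,1)$ | $\frac12c_{0,1}$ | $(2,2)$ | $\frac12(c_{0,1}+c_{1,1})$ |
| $(2,1)$ | $c_{1,1}$ | $(2,1,1)$ | $c_{1,2}+c_{0,1}c_{1,1}$ |
| $(1,1,1)$ | $\frac13(c_{0,1}^2+c_{0,2})$ | $(1,1,1,1)$ | $\frac14(c_{0,1}^3+3c_{0,1}c_{0,2}+c_{0,3})$ |
| $(3,1)$ | $c_{2,1}$ | $(2,2,1)$ | $c_{1,2}+c_{0,1}c_{1,1}+c_{1,1}^2$ |

Centralizers of semisimple elements are products of general linear groups over extensions of $F$. So Arthur's descent formula [A4, (8.1)] reduces every coefficient $a^L(S,\gamma)$ for $GL(n)$ to Theorem B.

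To state the bounds, put
$$\Sigma_k(S)=\sum_{(k_v)}\ \prod_{v:\,k_v>0}\frac{(\log q_v)^{k_v}}{q_v-1}.$$
The sum is over integers $k_v\ge0$, indexed by the finite places of $S$, with $\sum k_v\le k$.

**Theorem C.** *We have*
$$\frac{|a^G(S,\mathfrak o_\mu)|}{\operatorname{vol}_M}\ll_{n,d}\rho^{-b}(\log 3D_F)^{b(d+1)}\,\Sigma_b(S)\ll_{n,d,\varepsilon}D_F^{\varepsilon}\,\Sigma_b(S)$$
*for every $\varepsilon>0$. Moreover, $\Sigma_b(S)\ll_{n,d}\log^b(2+|S|)$.*

The second inequality of [Ma, Conjecture 1.3] asks for the bound $D_F^\varepsilon\,\Sigma_{n-1}(S)$. Theorem C proves it, with $b$ in place of $n-1$. The first inequality of that conjecture concerns $|a^G|$ itself and depends on the Haar measures; we return to it in §7.

### 1.5. Sources of ideas

The canonical flags and the cusp estimate in §5 adapt arguments of [C1, CL]. Describing unipotent terms by zeta integrals is Hoffmann's programme [Ho]. Arm–leg products of zeta values, and the truncation behind Lemma 2.1, are suggested by Schiffmann's work [Sc], which [C3] brought to the trace formula. The logarithmic shape of Theorem B is suggested by the conjecture of Hausel and Rodriguez-Villegas, whose orbit-by-orbit refinement is discussed in [CL].

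## 2. Combinatorics of the weight

For distinct $i,j\notin I$ put
$$\gamma_{I;i,j}(z)=z(I\cup\{i,j\})-z(I\cup i)-z(I\cup j)+z(I).$$
A set function is *submodular* if all these numbers are $\le0$. Such functions form a cone with nonempty interior. Put
$$\Pi(z)=\{H\in\mathbb R^r:\ H(I)\le z(I)\text{ for all }I,\ \ H([r])=z([r])\},$$
and measure volumes using any $r-1$ of the coordinates.

If $z$ is submodular, then $(z_P)$ is a positive orthogonal family with convex hull $\Pi(z)$, and $w(z)=\operatorname{vol}\Pi(z)$ ([A1, §3], [A2, §6]). All the weights are unchanged when an additive function is added to $z$.

A group $Q\in\mathcal F(M)$ corresponds to an ordered set partition $(B_1,\dots,B_k)$ of $[r]$. Put $I_j=B_1\cup\dots\cup B_j$. For $i\in B_j$ and $J\subset B_j$ define
$$\beta_i=z(I_{j-1}\cup i)-z(I_{j-1}),$$
$$z^{(j)}(J)=z(I_{j-1}\cup J)-z(I_{j-1})-\sum_{i\in J}\beta_i,\qquad D_j=-z^{(j)}(B_j).$$
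The map $z\mapsto z^{(j)}$ sends $\mathcal D_\mu$ to $\mathcal D_{\mu_{B_j}}$. Up to translation, the family $(z_P)_{P\subset Q}$ is the product of the families attached to the $z^{(j)}$. Hence
$$w_M^Q(z)=\prod_jw(z^{(j)}).\tag{4}$$

**Lemma 2.1.** *For every set function $z$,*
$$w(z)=\sum_{Q=(B_1,\dots,B_k)}(-1)^{k-1}\sum_m\prod_{j=1}^k\frac{D_j^{m_j}}{m_j!}.$$
*The inner sum is over integers $m_j\ge0$ with $\sum m_j=r-1$ and $m_1+\dots+m_j\ge|I_j|$ for all $j<k$.*

*Proof.* Both sides are polynomials, so we may assume that $z$ is submodular. Then $D_j\ge0$. In the hyperplane $H([r])=z([r])$ let
$$\Pi_Q=\{H:\ H_i\le\beta_i\text{ for all }i,\ \ H(I_j)>z(I_j)\text{ for }0<j<k\}.$$
We claim that
$$1_{\Pi(z)}=\sum_Q(-1)^{k-1}1_{\Pi_Q}.\tag{5}$$

Fix $H$ and put $\phi=H-z$. This function is supermodular and vanishes at $\emptyset$ and $[r]$. Call $I$ *closed* if $\phi(I\cup i)\le\phi(I)$ for all $i\notin I$. The increments $\phi(I\cup i)-\phi(I)$ increase with $I$. This has two consequences:

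* an intersection of closed sets is closed;
* $H\in\Pi_Q$ if and only if $I_0,\dots,I_{k-1}$ are closed and $\phi(I_j)>0$ for $0<j<k$.

If $\emptyset$ is not closed, both sides of (5) vanish at $H$. Otherwise let $\mathcal C$ be the poset of closed sets on which $\phi>0$. The right side of (5) is the sum of $(-1)^{|c|}$ over all chains $c$ in $\mathcal C$, including the empty chain.

If $H\in\Pi(z)$, then $\mathcal C$ is empty and the sum is 1. If not, a maximizer $I^*$ of $\phi$ lies in $\mathcal C$. For $I\in\mathcal C$ we have
$$\phi(I\cap I^*)\ge\phi(I)+\phi(I^*)-\phi(I\cup I^*)\ge\phi(I)>0,$$
so $I\cap I^*\in\mathcal C$. The inclusions $I\supset I\cap I^*\subset I^*$ contract the order complex of $\mathcal C$, so the sum is 0. This proves (5).

In the coordinates $y_i=\beta_i-H_i$, the set $\Pi_Q$ is given by
$$y_i\ge0,\qquad y([r])=D_1+\dots+D_k,\qquad y(I_j)<D_1+\dots+D_j\quad(j<k).$$
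We compute its volume as in [PS]. Order $[r]$ compatibly with $Q$. The $r-1$ proper partial sums of $y$ form an increasing sequence in an interval, which we cut into consecutive pieces of lengths $D_1,\dots,D_k$. The sequences with $m_j$ terms in the $j$-th piece have volume $\prod D_j^{m_j}/m_j!$. Up to a null set, the inequalities say that $m_1+\dots+m_j\ge|I_j|$. Now integrate (5). ∎

**Proposition 2.2.** *Let $\mathbb E$ be a linear form on the polynomials on $\mathcal D$. Suppose that for all $Q$ and all $m_j\ge0$,*
$$\mathbb E\Bigl[\prod_jD_j^{m_j}/m_j!\Bigr]=\prod_j[s^{m_j}]\Psi_{\mu_{B_j}}(s).$$
*Then $\mathbb E[w]=\kappa_\mu[\psi]$.*

*Proof.* In Lemma 2.1 put $p_j=m_j-|B_j|$. The conditions on $m$ become $\sum p_j=-1$ and $p_1+\dots+p_j\ge0$ for $j<k$.

We use the cycle lemma of Dvoretzky–Motzkin and Raney: an integer sequence with sum $-1$ has exactly one cyclic rotation satisfying these inequalities. It is the rotation that starts just after the first minimum of the partial sums.

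The product in the hypothesis is invariant under simultaneous rotation of $(B_j)$ and $(m_j)$. We may therefore drop the inequalities and sum over cyclically ordered set partitions. A set partition with $k$ blocks has $(k-1)!$ cyclic orders. ∎

For $u\in\mathbb R^E$ write $u\cdot\xi=\sum u_i\xi_i$. Give $(\mathbb R^r)^{W_\mu}$ the Lebesgue measure $dx$ with one coordinate for each class. Let $\Phi(z)$ be the volume of $\Pi(z)\cap(\mathbb R^r)^{W_\mu}$ for the quotient of $dx$ by $d(x([r]))$.

**Lemma 2.3.**

1. *If $z\in\mathcal D$ and $\gamma_{I;i,j}(z)=0$ whenever $n_i\ne n_j$, then $z=\sum_{i\in E}\gamma_{[i-1];i,i+1}(z)\,\xi_i$.*
2. *For each $Q$, the map $\mathcal D_\mu\to\bigoplus_j\mathcal D_{\mu_{B_j}}$ sends each $\xi_i$ either to $0$ or to one of the vectors $\xi$ of one summand. Each of the latter is obtained exactly once.*
3. *If $z$ is $W_\mu$-invariant, then $\int_{\mathbb R_{\ge0}^E}\Phi(z+u\cdot\xi)\,du=|W_\mu|^{-1}\operatorname{vol}\Pi(z)$.*
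4. *The polynomial $w(z+u\cdot\xi)$ has degree at most $b$ in $u$.*

*Proof.* (1) The value $z(I)$ is a function of the numbers $|I\cap C|$, and its mixed second differences vanish. So it is a sum of functions of one variable, each vanishing at 0 and 1. Such a function is a combination of the functions $k\mapsto\max(0,k-l)$, with its second differences as coefficients.

(2) For a class $C$ put $k_j=|I_j\cap C|$. The function $\max(0,k-l)$ is affine on $[k_{j-1},k_j]$ unless $k_{j-1}<l<k_j$. In that case it gives the function with parameter $l-k_{j-1}$ on the class $B_j\cap C$.

(3) The inequalities $u_i=H_i-H_{i+1}\ge0$, for $i\in E$, define a fundamental domain for $W_\mu$. Let $x\in(\mathbb R^r)^{W_\mu}$ agree with $H$ at the first element of each class. Then $dH=dx\,du$, and
$$\max_{\sigma\in W_\mu}H(\sigma I)=x(I)-(u\cdot\xi)(I).$$
Thus $H\in\Pi(z)$ if and only if $x\in\Pi(z+u\cdot\xi)$.

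(4) It suffices to treat submodular $z$. For $u\ge0$, the function $z-u\cdot\xi$ is also submodular. On its polytope all coordinates are $O(1+|u|)$. For each class $C$, the sum $H(C)$ stays in an interval of length $z(C)+z([r]\setminus C)-z([r])$, which is independent of $u$. These sums account for $r-b-1$ of the $r-1$ dimensions. So the volume is $O((1+|u|)^b)$ on the orthant, which bounds the degree. ∎

## 3. Local theory

Given a Jordan basis of $Y$, let $V_I=V_I(Y)$ be the span of the vectors in $\omega_I$. Then $V_{[k]}=\ker Y^k$. If $I\subset J$, then $V_I\subset V_J$, and the remaining basis vectors of $V_J$ give a Jordan basis of type $\mu_{J\setminus I}$ in $V_J/V_I$.

**Lemma 3.1.** *Let $Y$ have type $\mu$ on a vector space $V$ over any field. Then $V_I$ is the only $Y$-stable subspace $V'$ such that $Y$ has type $\mu_I$ on $V'$ and type $\mu_{[r]\setminus I}$ on $V/V'$.*

*Proof.* Fix $c$, and put $h=h_c(I)$ and $h'=h_c([r]\setminus I)$. The space $\{x:Y^{h'}x\in V',\ Y^{h+h'}x=0\}$ has dimension at least
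$$\dim\ker(Y^{h'}|V/V')+\dim\ker(Y^h|V')=\sum_{n_i\ge c}n_i=\dim\ker Y^{h+h'}.$$
So it equals $\ker Y^{h+h'}$, and $e_{c,h}=Y^{h'}e_{c,h+h'}$ lies in $V'$. Hence $V_I\subset V'$. The two spaces have the same dimension. ∎

Let $P_0\in\mathcal P(M)$ be block upper triangular. For $U\in\mathfrak n_{P_0}$, let $A_i$ be its $(i,i+1)$ block, of size $n_i\times n_{i+1}$. Then $U\in\mathfrak o$ exactly when all the $A_i$ are injective. In that case the flag $(\ker U^k)_k$ is the standard one.

**Lemma 3.2.**

1. *The function $\delta_Y$ is independent of the Jordan basis and invariant under $K_v$-conjugation.*
2. *For $U\in\mathfrak n_{P_0}\cap\mathfrak o$, we have $e^{-\delta_U([r])}=\prod_{k=2}^r\|\wedge^{n_k}(A_1\cdots A_{k-1})\|$.*
3. *Let $P\in\mathcal P(M)$ with $P\subset Q$. For almost all $U\in\mathfrak n_P(F_v)$, we have $\delta_U^{(j)}=\delta_{U_j}$, where $U_j$ is the diagonal block of $U$ belonging to $B_j$.*

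*Proof.* Give subspaces and quotients their induced norms. The norm of a top exterior product is multiplicative along a flag.

The map $Y^{k-1}$ sends the basis $(e_{c,k})_c$ of $\ker Y^k/\ker Y^{k-1}$ to the basis $(e_{c,1})_{c\le n_k}$ of $V_{\{k\}}$. Therefore
$$e^{-\delta_Y([r])}=\prod_k\bigl\|\det\bigl(Y^{k-1}:\ker Y^k/\ker Y^{k-1}\to V_{\{k\}}\bigr)\bigr\|.$$
This gives (2). Applied to the restrictions $Y|V_I$, it gives (1).

For generic $U\in\mathfrak n_P$, Lemma 3.1 shows that $(V_{I_j}(U))_j$ is the flag of $Q$. For $J\subset B_j$, the ratio $\|\omega_{I_{j-1}\cup J}\|/\|\omega_{I_{j-1}}\|$ is the norm of the vector $\omega_J$ attached to $U_j$. This gives (3). ∎

We use one substantial result of [C1], the identification of Arthur's weights. The family $(-R_P(g))_P$ of [C1, §5.3] is, by its definition, the family $(z_P)$ for $z(I)=\log\|g^{-1}\omega_I\|$, where $\omega_I$ is attached to $X$. This $z$ differs from $\delta_{g^{-1}Xg}$ by an additive function. So [C1, §§7.3, 8.5, 12.5] states that, over $F_v$ or $F_S$, and for $L\in\mathcal L(M)$,
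$$J_L^G(\operatorname{Ind}_M^L0,f)=\int f(Y)\,w_L^G(\delta_Y)\,dY.\tag{6}$$

Now let $v$ be finite, and write $q=q_v$. By (3), $\mathbf 1_v(Y)\,dY_v$ is a probability measure. Let $m_v=m_{v,\mu}$ be the law of $\delta_Y$. For every $P\in\mathcal P(M)$, it is also the law of $\delta_U$ for $U$ uniform in $\mathfrak n_P(\mathcal O_v)$.

**Lemma 3.3.**

1. *For each $Q$, the $\delta_Y^{(j)}$ are independent, with laws $m_{v,\mu_{B_j}}$.*
2. *The variable $\delta_Y([r])/\log q$ has the law of $\sum_\square l(\square)N_\square$, where the $N_\square$ are independent nonnegative integers with $\Pr(N_\square\ge k)=q^{-k(1+a(\square))}$. In particular, for $\operatorname{Re}s>-1/r$,*
$$\int e^{-s\,z([r])}\,dm_v(z)=\prod_\square\psi_{v,a(\square)}(l(\square)s).$$

*Proof.* Part (1) follows from Lemma 3.2(3), since the diagonal blocks are independent.

For (2) we use the $p$-adic form of Bartlett's decomposition. Let $A$ be a uniform integral $m\times m'$ matrix with $m\ge m'$. Reducing one column at a time gives $A=kR$, with $k\in GL_m(\mathcal O_v)$ and $R$ upper triangular. At each step the remaining columns stay uniform. So the $|R_{cc}|$ are independent, and $|R_{cc}|$ has the law of the norm of a uniform vector in $\mathcal O_v^{m-c+1}$.

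Put $k_r=1$, and write successively $A_ik_{i+1}=k_iR_i$ for $i=r-1,\dots,1$. Given $A_{i+1},\dots,A_{r-1}$, the matrix $A_ik_{i+1}$ is uniform. Hence all the $|(R_i)_{cc}|$ are independent, and the valuation of $(R_i)_{cc}$ has the law of $N_{(i,c)}$.

Since $A_1\cdots A_{j-1}k_j=k_1R_1\cdots R_{j-1}$, Lemma 3.2(2) gives
$$e^{-\delta_U([r])}=\prod_{i<j}\ \prod_{c\le n_j}|(R_i)_{cc}|=\prod_{i<r}\ \prod_{c\le n_{i+1}}|(R_i)_{cc}|^{l(i,c)}.$$
All other boxes have leg 0. ∎

Give $\mathcal D$ the norm $|z|=\max|\gamma_{I;i,j}(z)|$, so that $|\xi_i|=1$. Let $\mathcal M$ be the Banach algebra, under convolution, of complex measures on $\mathcal D$ with
$$\|\nu\|=\int e^{|z|/8}\,d|\nu|<\infty.$$
Write $[z]$ for a Dirac mass, and $1=[0]$. The transform $\hat\nu(\Lambda)=\int e^{-\Lambda(z)}d\nu$ is holomorphic for $|\operatorname{Re}\Lambda|<1/8$. Define the convolution product
$$\theta_v=\prod_{i\in E}\zeta_v(1)\bigl(1-q^{-1}[\xi_i\log q]\bigr),\qquad\text{so that}\quad \hat\theta_v(\Lambda)=\prod_{i\in E}\frac{\zeta_v(1)}{\zeta_v(1+\Lambda(\xi_i))}.$$

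**Proposition 3.4.**

1. *We have $\|m_v*\theta_v-1\|\ll_nq^{-3/2}$.*
2. *For $f_S\in\mathcal S(\mathfrak g(F_S))$, the image $m_S$ of $f_S(Y)\,dY$ under $\delta$ lies in $\mathcal M$.*

*Proof.* (1) Take the ordered partition $(I,\{i,j\},\text{the rest})$, omitting empty blocks. The number $\gamma_{I;i,j}(z)$ is the value at $\{i,j\}$ of the function attached to the block $\{i,j\}$. Suppose $n_i\ge n_j$. By Lemma 3.3, $\gamma_{I;i,j}(\delta_Y)/\log q$ is a sum of independent geometric variables with ratios
$$q^{-(n_i-n_j+1)},\ \dots,\ q^{-n_i}.$$
It follows that $\int e^{|z|/2}dm_v\ll_n1$. It also follows that, when $n_i\neq n_j$, this second difference is nonzero with probability $O(q^{-2})$.

For $i\in E$, we have $\gamma_{[i-1];i,i+1}(\delta_U)=-\log|\det A_i|$. These variables are independent. Each equals $\log q$ with probability $q^{-1}+O(q^{-2})$, and exceeds $\log q$ with probability $O(q^{-2})$. By Lemma 2.3(1), the measure $m_v$ therefore has

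* mass $1-b/q+O(q^{-2})$ at $0$;
* mass $q^{-1}+O(q^{-2})$ at each point $\xi_i\log q$;
* mass $O(q^{-2})$ elsewhere.

By Hölder's inequality, the last part has norm $O((q^{-2})^{3/4})$. Put $y=q^{-1}\sum_{i\in E}([\xi_i\log q]-1)$, so that $\|y\|\ll q^{-7/8}$. Then in $\mathcal M$,
$$m_v=1+y+O(q^{-3/2}),\qquad\theta_v=1-y+O(q^{-7/4}).$$
Multiplying gives (1).

(2) It suffices to show that each $e^{\pm\gamma_{I;i,j}(\delta_Y)/8}$ is integrable against $|f_S|\,dY$. Suppose $n_i\ge n_j$, and use (3) with an ordering that begins with $I,i,j$. By Lemma 3.2,
$$e^{-\gamma_{I;i,j}(\delta_U)}=\prod_{v\in S}\|\wedge^{n_j}A\|_v,$$
where $A$ is the $(i,j)$ block of $U$. This function has polynomial growth. It is at least $|\det A'|_S$ for a fixed maximal square submatrix $A'$ of $A$. Finally, $|\det|^{-1/8}$ is integrable against Schwartz functions. ∎

## 4. The global zeta integral

For a subspace $V'\subset F^n$, let $\omega$ generate its top exterior power. For $g\in G(\mathbb A)$ put
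$$\deg_gV'=-\sum_v\log\|g_v^{-1}\omega\|_v.$$
Let $x(g)=(\deg_gV_{\{i\}}(X))_i\in(\mathbb R^r)^{W_\mu}$. By the definition of $\delta$,
$$\deg_gV_I(X)=x(g)(I)-\delta_{g^{-1}Xg}(I),\qquad \deg_gF^n=\log|\det g|.\tag{7}$$

**Lemma 4.1.** *Let $G_X$ be the centralizer of $X$. For measurable $\phi\ge0$,*
$$\int_{G_X(F)\backslash G(\mathbb A)}\phi(g^{-1}Xg,x(g))\,dg=\operatorname{vol}_M\int_{\mathfrak o(\mathbb A)}\int\phi(Y,x)\,dx\,d^*Y.$$

*Proof.* Both sides scale in the same way with $dm$ and with the additive measures. We may therefore assume that $\operatorname{vol}(F\backslash\mathbb A)=1$, and that $dm$ is the Tamagawa measure $\rho^{-r}\prod_v\zeta_v(1)^r|\omega_M|_v$, where $\omega_M$ is an invariant top-degree form. Then $\operatorname{vol}_M=1$ [We].

The group $G_X\subset P_0$ is unimodular. It is the semidirect product of a unipotent group with the general linear groups of the $r-b$ successive quotients of the flag $(V_{\{i\}})$ in $\ker X$. Give it the Tamagawa measure
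$$\rho^{-(r-b)}\prod_v\zeta_v(1)^{r-b}|\omega_{G_X}|_v.$$
An element $h\in G_X(\mathbb A)$ translates $x(g)$ by $(\log|\det(h|V_{\{i\}})|)_i$. These determinants, one for each class, form a basis of the characters of $G_X$. The Tamagawa number of $G_X$ is 1 [We]. So integration over $G_X(F)\backslash G_X(\mathbb A)$ gives exactly $dx$.

The map $p\mapsto p^{-1}Xp$ identifies $G_X\backslash P_0$ with $\mathfrak n_{P_0}\cap\mathfrak o$, also on $F_v$-points. The quotient of the left invariant form $\omega_M\wedge\omega_{N_{P_0}}$ by $\omega_{G_X}$ transforms under $P_0$ by the same character as $dU$. The two forms thus differ by an element of $F^\times$, which the product formula removes. By (3), the quotient measure on $G_X(\mathbb A)\backslash G(\mathbb A)$ is $d^*Y$. ∎

**Proof of Theorem A(1).** Write $f=f_S\otimes\mathbf 1^S$. By Proposition 3.4, the convolution product
$$\nu^S=\prod_{v\notin S}(m_v*\theta_v)$$
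converges in $\mathcal M$, and $\|\nu^S\|\ll_{n,d}1$. Therefore, in the stated region, the Euler product for $Z$ converges absolutely and
$$Z(f,\Lambda)=\hat m_S(\Lambda)\,\hat\nu^S(\Lambda)\prod_{i\in E}\frac{\zeta^S(1+\Lambda(\xi_i))}{\rho^S}.$$
The same computation with $|f|$ and $\operatorname{Re}\Lambda$ gives the absolute convergence of the integral. We obtain
$$Z^*(f,\Lambda)=\hat m_S(\Lambda)\,\mathcal E_\mu^S(\Lambda),\qquad \mathcal E^S_\mu(\Lambda)=\hat\nu^S(\Lambda)\prod_{i\in E}\psi_0^S(\Lambda(\xi_i)).\tag{8}$$
This function is holomorphic near 0. ∎

We also need this factorization for the measures themselves. Put
$$A(u)=\frac1{\rho^S}\sum_{N\mathfrak a\le e^u}\frac1{N\mathfrak a},$$
where $\mathfrak a$ runs over the integral ideals prime to $S$. Write $\xi_*$ for push-forward under $u\mapsto u\cdot\xi$. By uniqueness of Laplace transforms, the image $m_f$ of $f\,d^*Y$ under $\delta$ is
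$$m_f=m_S*\nu^S*\xi_*(dA^{\otimes E}).\tag{9}$$

The number of these ideals of norm at most $y$ is $\rho^Sy+O(y^{1-1/d})$, by Weber's classical estimate. Partial summation gives
$$A(u)=0\quad(u<0),\qquad A(u)=u+\text{const}+O(e^{-u/d})\quad(u\ge0).\tag{10}$$

## 5. Proof of Theorem A(2)

A real Schwartz–Bruhat function is dominated by a nonnegative one, so by linearity we may assume $f\ge0$. Fix $T_0$ in the open positive chamber, put $T=\tau T_0$, and let $\tau\to\infty$. In this section constants may depend on $F$, $f$ and $T_0$.

### 5.1. Truncating along the canonical subspaces

For $Y\in\mathfrak o(F)$, put $F_Y(g)=1$ if $\deg_gV_I(Y)\le t_T(I)$ for all $I$, and $F_Y(g)=0$ otherwise.

**Lemma 5.1.** *For some $c>0$,*
$$\int_{G(F)\backslash G(\mathbb A)^1}\sum_{Y\in\mathfrak o(F)}|F_Y(g)-F^G(g,T)|\,f(g^{-1}Yg)\,dg=O(e^{-c\tau}).$$

*Proof.* The elements of a Siegel set have the form $g=a_Hy$, with $y$ in a fixed compact set. Here $a_H=\operatorname{diag}(e^{H_i/d})$ at the archimedean places, with $H\in\mathbb R^n$ and $\sum H_i=0$. The numbers $\alpha_m(H)=H_m-H_{m+1}$ are bounded below, and $\deg_gF^m=\varpi_m(H)$.

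The image of $dg$ under $g\mapsto H$ is $O(\Delta(H)^{-1}dH)$, where $\Delta(H)=\prod_{i<j}e^{H_i-H_j}$. By definition, $F^G(\cdot,T)$ is the characteristic function of the image of the subset where $\varpi_m(H)\le\varpi_m(T)$ for all $m$. Note that $\alpha_m=2\varpi_m-\varpi_{m-1}-\varpi_{m+1}$.

*Step 1: $F^G\le F_Y$ for large $\tau$.* Let $g$ lie in that subset. An $m$-dimensional subspace $V'\ne F^m$ has a nonzero Plücker coordinate with index $J\neq[m]$. The product formula gives
$$\begin{aligned}\deg_gV'&\le\sum_{j\in J}H_j+O(1)\le\varpi_m(H)-\alpha_m(H)+O(1)\\&\le\tfrac12(\varpi_{m-1}+\varpi_{m+1})(H)+O(1)\le\varpi_m(T)-\tfrac12\alpha_m(T)+O(1).\end{aligned}$$
So every rational subspace of dimension $m$ has degree at most $\varpi_m(T)$. This property of $g$ is invariant under $G(F)$.

*Step 2: choice of a cusp.* Suppose that $g$ is in the Siegel set and $F^G(g,T)=0$. We claim that for some $m$,
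$$\varpi_m(H)>\varpi_m(T)\qquad\text{and}\qquad\alpha_m(H)\ge c(\tau+|H|).\tag{11}$$
Let $C$ be a large constant. If $|H|>C\tau$, choose $m$ to maximize $\alpha_m(H)$. Then $\alpha_m(H)\gg|H|$ and $\varpi_m(H)\ge\frac12\alpha_m(H)-O(1)$, so (11) holds. If $|H|\le C\tau$, choose $m$ to maximize $\varpi_m(H-T)$. The maximum is positive, and maximality gives $\alpha_m(H-T)\ge0$. So (11) holds again.

If $F_Y(g)=1$, the first inequality in (11) shows that $F^m$ is not one of the spaces $V_I(Y)$. Call such $Y\in\mathfrak o(F)$ *bad*.

*Step 3: counting bad elements.* There is a fractional ideal $\mathfrak l$ such that
$$f(g^{-1}Yg)\ll\prod_{i,j}\phi_{ij}(Y_{ij}),\qquad \phi_{ij}(x)=1_{\mathfrak l}(x)\bigl(1+e^{(H_j-H_i)/d}|x|\bigr)^{-d-1},$$
where $|x|$ is a norm on $F\otimes\mathbb R$. The sum of $\phi_{ij}$ over $F$ is $\asymp e^{H_i-H_j}$ for $i\le j$, and $\asymp1$ for $i>j$. So the majorant is $O(\Delta(H))$ times a probability measure on $\mathfrak g(F)$ with independent entries.

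Put $p=e^{-\alpha_m(H)}$. For $i\le m<j$ we have $H_i-H_j\ge\alpha_m(H)-O(1)$. Hence each value of $Y_{ij}$ has probability $O(p)$, and the event $Y_{ji}\ne0$ has probability $O(p)$. In particular, $Y$ fails to preserve $F^m$ with probability $O(p)$.

Now consider bad $Y$ that preserve $F^m$, and condition on the two diagonal blocks. They are nilpotent, of types $\mu'$ and $\mu''$. By Lemma 3.1, the union of $\mu'$ and $\mu''$ is not $\mu$. By transitivity of induction, a generic upper right block gives an element of type $\mu'\cup\mu''$.

So the condition $Y\in\mathfrak o$ forces a power $Y^k$ to have less than its generic rank, where $k\le n$ depends only on $\mu,\mu',\mu''$. The upper right block then annihilates a fixed nonzero polynomial of degree at most $n^2$. By the Schwartz–Zippel argument (induction on the number of variables), this has probability $O(p)$.

The sum of $f(g^{-1}Yg)$ over bad $Y$ is therefore $O(\Delta(H)e^{-\alpha_m(H)})$. By (11), the integral in the lemma is $\ll\int e^{-c(\tau+|H|)}dH\ll e^{-c\tau}$. ∎

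We now unfold the integral with $F_Y$ to $G_X(F)\backslash G(\mathbb A)^1$ and apply (7) and Lemma 4.1. That lemma can be restricted to $\log|\det g|=0$, since the fibres of $\log|\det|$ are central translates of one another. Put $t=t_{T_0}$. By (1) and Lemma 5.1,
$$J_{\mathfrak o}^{\tau T_0}(f)=\operatorname{vol}_M\cdot\,\mathcal I(\tau)+o(1),\qquad \mathcal I(\tau)=\int_{\mathcal D}\Phi(\tau t+z)\,dm_f(z).\tag{12}$$

### 5.2. Asymptotics of $\mathcal I(\tau)$

The sequence $m\mapsto\varpi_m(T_0)$ is strictly concave and vanishes at $0$ and $n$. Hence $t([r])=0$, and $t(I)>0$ for proper nonempty $I$, and all the $\gamma_{I;i,j}(t)$ are negative.

Choose a smooth $\chi\ge0$, supported in $[-1,1]$, with integral 1. For $0<\varepsilon<1$ put $\chi_\varepsilon(u)=\varepsilon^{-1}\chi(u/\varepsilon)$. Define $\mathcal I_\varepsilon$ like $\mathcal I$, with $dA$ replaced by $dA*\chi_\varepsilon$ in (9).

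We first compare $\mathcal I$ with $\mathcal I_\varepsilon$. Let $y\in\mathcal D$ satisfy $|y|\le b\varepsilon$, and put $y'(I)=y(I)-|I|\,y([r])/r$. Translation gives $\Phi(z+y)=\Phi(z+y')$. Also $|y'(I)|\le C\varepsilon\,t(I)$ for all $I$, with a constant $C$. Since $\Phi(z)$ increases with $z$ when $z([r])$ is fixed, and $m_f\ge0$, we get
$$\mathcal I_\varepsilon(\tau-C\varepsilon)\le\mathcal I(\tau)\le\mathcal I_\varepsilon(\tau+C\varepsilon).\tag{13}$$

Put $\sigma_\varepsilon=A*\chi_\varepsilon''$. By (10), $|\sigma_\varepsilon(u)|\ll\varepsilon^{-2}e^{-|u|/d}$. Moreover
$$dA*\chi_\varepsilon=1_{[0,\infty)}*\sigma_\varepsilon,\qquad\hat\sigma_\varepsilon(s)=\psi_0^S(s)\,\hat\chi(\varepsilon s).$$
Let $\nu_\varepsilon=m_S*\nu^S*\xi_*(\sigma_\varepsilon^{\otimes E})$. For some $c>0$,
$$\int e^{c|z|}d|\nu_\varepsilon|\ll\varepsilon^{-2b},\qquad \hat\nu_\varepsilon(\Lambda)=Z^*(f,\Lambda)\prod_{i\in E}\hat\chi(\varepsilon\Lambda(\xi_i)).\tag{14}$$

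Lemma 2.3(3) and Fubini's theorem give
$$|W_\mu|\,\mathcal I_\varepsilon(\tau)=\int\operatorname{vol}\Pi(\tau t+z)\,d\nu_\varepsilon(z).$$
For $|z|\le c_1\tau$, with $c_1>0$ small, the function $\tau t+z$ is submodular, so the volume equals $w(\tau t+z)$. For all $z$, both quantities are $O((\tau+|z|)^{r-1})$. By (14), replacing the volume by $w$ costs $O(\varepsilon^{-2b}e^{-c_2\tau})$ for some $c_2>0$.

Also by (14), the Taylor coefficients of $\hat\nu_\varepsilon$ and $Z^*$ of order less than $r$ differ by $O(\varepsilon)$. Hence
$$|W_\mu|\,\mathcal I_\varepsilon(\tau)=w(\tau t-\partial_\Lambda)Z^*(f,\Lambda)\big|_{\Lambda=0}+O(\varepsilon\tau^{r-1})+O(\varepsilon^{-2b}e^{-c_2\tau}).$$

Take $\varepsilon=\tau^{-r}$ and use (12) and (13). The two sides of Theorem A(2) then differ by $o(1)$ along every ray in the open chamber. Both are polynomials in $T$, so they are equal. ∎

## 6. Proof of Theorem B

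By (6), $J_M^G(0,\mathbf 1_v)=\int w\,dm_v$. Lemma 3.3 verifies the hypothesis of Proposition 2.2 for integration against $m_v$. This proves the local formula.

For a polynomial $p$ on $\mathcal D$ put
$$\mathbb E^S[p]=p(-\partial_\Lambda)\,\mathcal E_\mu^S(\Lambda)\big|_{\Lambda=0}.$$
We need two properties of $\mathcal E_\mu^S$.

First, fix $Q$ and let $\Lambda(z)=\sum_j\Lambda_j(z^{(j)})$. Then
$$\mathcal E_\mu^S(\Lambda)=\prod_j\mathcal E^S_{\mu_{B_j}}(\Lambda_j).\tag{15}$$
Indeed, each $\hat m_v$ factors in this way by Lemma 3.3(1). Each $\hat\theta_v$, and the product of the $\psi_0^S$, factor by Lemma 2.3(2), because a factor with $\Lambda(\xi_i)=0$ equals 1.

Second, let $\Lambda(z)=s\,z([r])$. Then
$$\mathcal E_\mu^S(\Lambda)=\prod_\square\psi^S_{a(\square)}(l(\square)s).\tag{16}$$
To see this, note that the boxes with arm 0 and positive leg are the boxes $(i,n_i)$ with $i\in E$. Their legs are the numbers $\xi_i([r])$. So $\hat\theta_v$ cancels exactly the factors with arm 0 in Lemma 3.3(2), and (16) follows from (8).

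By (15) and (16), Proposition 2.2 applies to $\mathbb E^S$, for every partition. Combining it with (4) and (15) gives
$$\mathbb E^S[w_M^Q]=\prod_j\kappa_{\mu_{B_j}}[\psi^S].$$
This number depends only on the Levi factor $L$ of $Q$. We denote it by $\kappa^L$.

Arthur's product formula [A2, Lemma 6.3 and Corollary 6.4] provides functions $w'_Q$ such that
$$w(z+z')=\sum_{Q\in\mathcal F(M)}w_M^Q(z)\,w_Q'(z'),\qquad\sum_{Q\in\mathcal P(L)}w'_Q=w_L^G.$$
Theorem A at $T=0$, together with (8), the Leibniz rule and (6), now gives
$$\begin{aligned}J^0_{\mathfrak o}(f_S\otimes\mathbf 1^S)&=\frac{\operatorname{vol}_M}{|W_\mu|}\int f_S(Y)\,\mathbb E^S[w(\,\cdot+\delta_Y)]\,dY\\&=\frac{\operatorname{vol}_M}{|W_\mu|}\sum_{L\in\mathcal L(M)}\kappa^L\,J_L^G(\operatorname{Ind}_M^L0,f_S).\end{aligned}\tag{17}$$

It remains to put (17) in the form (2). Average it over the $|W|/(|W^M||W_\mu|)$ conjugates $M'$ of $M$ under $W$. Suppose that $(L,\mathfrak o')$ induces to $\mathfrak o$, and that the blocks of $\mathfrak o'$ have types $\mu^1,\dots,\mu^k$. The number of $M'\subset L$ with $\operatorname{Ind}_{M'}^L0=\mathfrak o'$ is $|W^L|/(|W^M|\prod_j|W_{\mu^j}|)$. So (17) becomes (2) with
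$$a^L(S,\mathfrak o')=\operatorname{vol}_M\prod_j\frac{\kappa_{\mu^j}[\psi^S]}{|W_{\mu^j}|}.$$

Taking products, we get the same expansion, with the same coefficients, for factorizable test functions on every Levi subgroup. Since $J_L^L(\mathfrak o',\cdot)\ne0$, these expansions determine the coefficients by induction on $\dim L$. They are therefore Arthur's coefficients (compare [A3, §8] and [C1, §12.7]). ∎

**Remark 6.1.** After rescaling the measures on the orbits, the table in §1.4 agrees with the known values for $n\le3$. It also agrees with the values in [WCZP] for $(3,1)$ and $(1,1,1,1)$.

For $(2,1,1)$, the introduction of [WCZP] states the value $2c_{1,2}$, whereas we obtain $c_{1,2}+c_{0,1}c_{1,1}$. The dependence on $S$ gives a check that does not use Theorem A. Compare (2) for $S$ and for $S\cup\{v\}$. For $L=GL(3)\times GL(1)$, formula (6) and Lemma 3.3 give
$$J_L^G(\mathfrak o_{(2,1)}\times0,\mathbf 1_v)=\psi_{v,0}'(0)+\psi_{v,1}'(0)\sim-\frac{\log q_v}{q_v}.$$
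The other weighted local terms are $O(q_v^{-2}\log^2q_v)$. So removing $v$ from the set of places must change $a^G/\operatorname{vol}_M$ by a quantity asymptotic to $-c_{1,1}\log q_v/q_v$. The term $c_{0,1}c_{1,1}$ has this variation, and $c_{1,2}$ does not.

## 7. Proof of Theorem C

By §6 and (8),
$$\kappa_\mu[\psi^S]=\int\Bigl[w\Bigl(z-\sum_{i\in E}\xi_i\,\partial_{s_i}\Bigr)\prod_{i\in E}\psi_0^S(s_i)\Bigr]_{s=0}d\nu^S(z).$$
The moments of $\nu^S$ of order less than $r$ are $O_{n,d}(1)$, uniformly in $F$ and $S$. By Lemma 2.3(4),
$$|\kappa_\mu[\psi^S]|\ll_{n,d}\ \max_{\sum k_i\le b}\ \prod_{i\in E}|c_{0,k_i}|.\tag{18}$$

We have
$$\psi_0^S(s)=\frac{s\,\zeta_F(1+s)}{\rho}\prod_{v\in S,\ v\nmid\infty}\Bigl(1+\frac{1-q_v^{-s}}{q_v-1}\Bigr).$$
Put $\ell=\log3D_F$. Rademacher's convexity bound [Ra, Thm 4] gives $|s\,\zeta_F(1+s)|\ll_d\ell^d$ for $|s|\le1/(2\ell)$. Cauchy's estimate then gives
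$$|c_{0,k}|\ll_{d,k}\rho^{-1}\ell^{d+k}\,\Sigma_k(S).$$

Next, $\Sigma_j\Sigma_k\le2^{j+k}\Sigma_{j+k}$. Indeed, a product of two terms is at most the term indexed by the sum of the two tuples, and each tuple has at most $2^{j+k}$ decompositions. Together with (18), this proves the first inequality of Theorem C. The second follows from the Brauer–Siegel bound $\rho\gg_{d,\varepsilon}D_F^{-\varepsilon}$, which holds for all fields of fixed degree [Br].

Put $N=2+|S|$. For $k\ge1$,
$$\sum_{v\in S,\ v\nmid\infty}\frac{(\log q_v)^k}{q_v-1}\ll_{d,k}\log^kN.$$
For the places with $q_v\le N^2$ this is Mertens' estimate, and each other place contributes $O_k(1/N)$. The quantity $\Sigma_b(S)$ is at most a sum of $O_b(1)$ products of such sums, of total degree at most $b$. So $\Sigma_b(S)\ll_{n,d}\log^bN$. ∎

**Comparison with Matz's formulation.** By Theorem B and the inequality for $\Sigma_j\Sigma_k$, the bound extends to Levi subgroups, with $b$ summed over the blocks. Matz uses self-dual local measures and Euclidean measures on the spaces $\mathfrak a_L$. The first change multiplies the normalized coefficient by a power of $\prod_{v\notin S}\operatorname{vol}\mathcal O_v$, which is at most 1. The second multiplies it by a constant depending only on the Levi subgroups. Neither affects the bound.

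Finally, suppose that the Haar measures satisfy $\operatorname{vol}_{GL(m)}\ll_{m,d}\rho$, as in the volume formula used in [Ma]. Since $b<r$ and $\rho\ll_d\ell^d$, the first inequality of Theorem C gives the effective bound
$$|a^G(S,\mathfrak o_\mu)|\ll_{n,d}(\log3D_F)^{n(d+1)}\,\Sigma_b(S).$$
For such measures this is the first inequality of her conjecture, with a power of $\log D_F$ in place of $D_F^\varepsilon$.

## References

Section numbers of [C1] and [C2] refer to the arXiv versions.

[A1] J. Arthur, *The characters of discrete series as orbital integrals*, Invent. Math. 32 (1976).

[A2] J. Arthur, *The trace formula in invariant form*, Ann. of Math. 114 (1981).

[A3] J. Arthur, *A measure on the unipotent variety*, Canad. J. Math. 37 (1985).

[A4] J. Arthur, *On a family of distributions obtained from orbits*, Canad. J. Math. 38 (1986).

[Br] R. Brauer, *On the zeta-functions of algebraic number fields*, Amer. J. Math. 69 (1947).

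[C1] P.-H. Chaudouard, *Sur la contribution unipotente dans la formule des traces d'Arthur pour les groupes généraux linéaires*, Israel J. Math. 218 (2017); arXiv:1411.3005.

[C2] P.-H. Chaudouard, *Sur certaines contributions unipotentes dans la formule des traces d'Arthur*, Amer. J. Math. 140 (2018); arXiv:1510.02783.

[C3] P.-H. Chaudouard, *Sur une variante des troncatures d'Arthur*, arXiv:1612.04411.

[CL] P.-H. Chaudouard and G. Laumon, *Sur le comptage des fibrés de Hitchin nilpotents*, arXiv:1307.7273.

[Ho] W. Hoffmann, *The trace formula and prehomogeneous vector spaces*, in Families of Automorphic Forms and the Trace Formula, Springer, 2016.

[HW] W. Hoffmann and S. Wakatsuki, *On the geometric side of the Arthur trace formula for the symplectic group of rank 2*, arXiv:1310.0541.

[Ma] J. Matz, *Bounds for global coefficients in the fine geometric expansion of Arthur's trace formula for GL(n)*, arXiv:1308.5392.

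[PS] J. Pitman and R. Stanley, *A polytope related to empirical distributions, plane trees, parking functions, and the associahedron*, Discrete Comput. Geom. 27 (2002).

[Ra] H. Rademacher, *On the Phragmén–Lindelöf theorem and some applications*, Math. Z. 72 (1959).

[Sc] O. Schiffmann, *Indecomposable vector bundles and stable Higgs bundles over smooth projective curves*, Ann. of Math. 183 (2016).

[WCZP] H. Wang, X. Cui, W. Zhang and Z. Peng, *The geometric expansion of the coarse trace formula of GL(4)*, arXiv:2611.27310.

[We] A. Weil, *Adeles and Algebraic Groups*, Birkhäuser, 1982.
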